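\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\HC}{\overline{\operatorname{HC}}}
\newcommand{\eu}{\mathsf{eu}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
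\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Harish-Chandra bimodules with arbitrary support]{Harish-Chandra bimodules with arbitrary support for quantized symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify Harish-Chandra bimodules with arbitrary associated variety over quantizations of conical symplectic singularities, in terms of invariants of their annihilators. They correspond to twisted local systems on covers of a symplectic leaf, subject to affine Weyl group conditions on the monodromy around the boundary. The main step is a structure theorem in dimension two: every primitive quotient of Gelfand--Kirillov dimension two, however non-reduced its associated graded, is related by a Morita context to a noncommutative Kleinian singularity.
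\end{abstract}

\maketitle

\section{Introduction}

Quantizations of conical symplectic singularities include central reductions of enveloping algebras and of finite W-algebras, spherical rational Cherednik algebras, and quantized quiver varieties. Their ideals, translation functors and wall-crossing functors are governed by Harish-Chandra bimodules. In this paper we classify these bimodules with no restriction on their support.

Let $\cA=\bigcup_{i\geq 0}\cA_{\leq i}$ be a filtered algebra with $\cA_{\leq0}=\C$, with $\gr\cA$ finitely generated, and with $[\cA_{\leq i},\cA_{\leq j}]\subseteq\cA_{\leq i+j-d}$ for a fixed $d>0$. A bimodule $M$ is \emph{Harish-Chandra} (HC) if it has a filtration with $\gr M$ finitely generated and $[\cA_{\leq i},M_{\leq j}]\subseteq M_{\leq i+j-d}$. Let $Y\subseteq\Spec\gr\cA$ be a closed conical Poisson subvariety which is a conical symplectic singularity. All ideals $\cJ$ that we consider are assumed to contain an ideal $\mathcal I$ with $\gr(\cA/\mathcal I)=\C[Y]$. Thus $\cA$ may be a quantization of $Y$, or the universal quantization if one wants different parameters on the two sides.

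The left and right annihilators $\cJ,\cJ'$ of an irreducible HC bimodule are primitive, and they have the same associated variety, the closure of a single symplectic leaf $L$ \cite{Gi}. So we fix primitive ideals $\cJ,\cJ'$ with associated variety $\overline L$, where $\dim L>0$. Let $\HC(\cJ,\cJ')$ be the category of HC bimodules killed by $\cJ$ on the left and by $\cJ'$ on the right, modulo those supported on $\overline L\setminus L$. The irreducible bimodules with annihilators $\cJ,\cJ'$ inject into the simple objects of this category. This is a bijection when HC bimodules have finite length, for instance when $Y$ has a symplectic resolution \cite{L3}.

These categories have been studied one family at a time. For enveloping algebras and symplectic reflection algebras, Losev embedded them into categories of equivariant finite-dimensional bimodules \cite{L1,L2}. The image was found for integral central characters by Losev and Ostrik \cite{LO}, and for type $A$ rational Cherednik algebras by Simental \cite{S1,S2}. For general $Y$, Losev \cite{L4} settled the case of a single quantization and $\cJ=\cJ'=0$, when no slice has type $E_8$; see also \cite[Section 5.6]{LMM} for different parameters. His answer is read off from the quantization parameter along the codimension two leaves. He suggested that general supports should interpolate between this case and the theory of finite-dimensional modules. The difficulty is that $\gr(\cA/\cJ)$ is usually not reduced and $\overline L$ is often not normal, so that $\cA/\cJ$ has no evident quantization parameter. We will see that it has one nevertheless.

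To state the result we need some notation. A \emph{parameter} for a finite group $\Gamma\subset \mathrm{SL}_2(\C)$ is a central element $c=1+\sum_{\gamma\neq1}c_\gamma\gamma$ of $\C\Gamma$. It defines the algebras of Crawley-Boevey and Holland \cite{CBH},
\[
H_c=(\C\langle x,y\rangle\rtimes\Gamma)/(xy-yx-c),\qquad A_c=eH_ce,
\]
where $e$ is the averaging idempotent. Let $\lambda_i$ be the traces of $c$ on the irreducible representations of $\Gamma$, and let $C$ be the affine Cartan matrix of the McKay graph. The affine Weyl group $W^a_\Gamma$ acts on parameters by $(s_i\lambda)_j=\lambda_j-C_{ij}\lambda_i$; it is trivial if $\Gamma=1$. For a character $\chi$ we put $\chi c=\sum\chi(\gamma)c_\gamma\gamma$.

The slice to a codimension two leaf of $\overline L$ meets $\overline L$ in a surface, whose components we call \emph{branches}. A branch $b$ is normalized by a quotient $\C^2/\Gamma_b$, and this gives a homomorphism $\Gamma_b\to\pi_1(L)$. We construct the following data.
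\begin{itemize}
\item A finite connected cover $L_\cJ\to L$. Its fiber is the set of irreducible representations of the slice algebra of $\cA/\cJ$ along $L$.
\item For each branch $b$ and each point $v$ of this fiber, a \emph{Kleinian type} $(N_{b,v},c_{b,v})$. Here $N_{b,v}$ is a normal subgroup of the stabilizer $\Gamma_v\subseteq\Gamma_b$, and $c_{b,v}$ is a parameter for $N_{b,v}$, taken up to its affine Weyl group.
\item A union $Z$ of components of $L_\cJ\times_LL_{\cJ'}$, and a twist $\beta$ on $Z$.
\end{itemize}
On each component of $Z$, the $\beta$-twisted local systems either are all zero, or are the projective representations of the finite algebraic fundamental group with a fixed cocycle. The types involve a choice, which can be altered by a character of $\Gamma_v$. The same choices trivialize $\beta$ along the branches, so a twisted local system has a \emph{local monodromy} at $(b,v,v')$, which is a representation of $\Gamma_v\cap\Gamma_{v'}$.

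\begin{theorem}\label{thm:main}
The category $\HC(\cJ,\cJ')$ is equivalent to the category of $\beta$-twisted local systems on $Z$ with the following property. Whenever the local monodromy $V$ at $(b,v,v')$ is nonzero,
\begin{enumerate}
\item the groups $N_{b,v}$ and $N_{b,v'}$ are equal, say to $N$;
\item $N$ acts on $V$ through a single character $\chi$;
\item $c_{b,v'}$ is conjugate to $\chi c_{b,v}$ under $W^a_N$.
\end{enumerate}
\end{theorem}

The conditions are empty where both stabilizers are trivial, so the non-normality of $\overline L$ by itself obstructs nothing. The simplest case of the theorem reads as follows.

\begin{corollary}\label{cor:main}
If $L_\cJ=L$, then $\HC(\cJ,\cJ)$ is equivalent to the category of representations of the quotient of $\pi_1^{\rm alg}(L)$ by the normal closure of the images of the groups $N_{b,v}$.
\end{corollary}

For the open leaf this is Losev's theorem, now without the restriction on $E_8$; see Proposition \ref{prop:N}. For the Cherednik algebra of $S_n$ with parameter $r/m$ and the leaf attached to $S_m^{\times k}$, the fundamental group is $S_k\times S_{n-mk}$, and the quotient is the group $S_k$ found in \cite{S1}. Theorem \ref{thm:main} is a classification relative to the primitive ideals. It does not list them, and we give no closed formula for the types. Each type is determined by an algebra of Gelfand--Kirillov dimension two, and the following structure theorem for such algebras is our second main result.

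\begin{theorem}\label{thm:surface}
Let $\cA$ be a prime filtered algebra as above. Assume that the reduced spectrum of $\gr\cA$ is an irreducible surface which is symplectic away from the vertex. Then there are a group $\Gamma$, a parameter $c$, and a Morita context between $\cA$ and $A_c$ whose two trace ideals have finite codimension.
\end{theorem}

This applies to all primitive quotients of dimension two of the algebras listed at the beginning. In particular, their Goldie rings are matrix algebras over the skew fields of the $A_c$. The theorem is a converse to the constructions of \cite{BW,BGK}, which start from $A_c$ and produce algebras with non-normal associated graded.

The reduction to codimension two follows the strategy of \cite{L4}. Twisted local systems appear in a similar role in \cite{LY}, and Azumaya algebras on nilpotent orbits in \cite{LP}. The new ingredient is the proof of Theorem \ref{thm:surface}. We measure by a \emph{defect} the failure of a quantized vector bundle on the punctured plane to have all its sections, and we lower the defect by elementary modifications in the spirit of Langton \cite{La}. The theory of noncommutative rank shows that the minimum is zero. A deformation argument, modeled on simultaneous resolution \cite{Ar}, then produces a line bundle.

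We use that the formal slices of $Y$ are conical. This is well known for the families above. In general it follows from Kaledin's conjecture, recently proved by Xu and Zhuang \cite[Theorem 6.2]{XZ}, by splitting off the leaf in homogeneous Darboux coordinates. Theorem \ref{thm:surface} does not depend on it.

In Section \ref{sec:micro} we describe bimodules over the leaf $L$. Section \ref{sec:plane} treats the punctured plane and proves Theorem \ref{thm:surface}. Kleinian types are introduced in Section \ref{sec:types}, and Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Microlocal bimodules}\label{sec:micro}

\subsection{Conventions}
Let $\cA_t=\bigoplus\cA_{\leq i}t^i$, and put $h=t^d$ and $S=\C[[t]]$. A bar over a module denotes reduction modulo $t$. Multiplying all degrees by $k$ amounts to adjoining $t^{1/k}$, and does not affect HC bimodules. We call this a \emph{refinement}, and use it freely.

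A $t$-flat $\cA_t$-bimodule $M$ is \emph{Poisson} if $[\cA_t,M]\subseteq hM$. Up to inverting $t$, HC bimodules are the finitely generated graded Poisson bimodules. The operators $h^{-1}\ad a$ lift the Hamiltonian vector fields. Hence, if a coherent sheaf on $Y$ carries these operators, its associated subvarieties are closures of leaves. Recall that there are finitely many leaves, and that the normalization of $\overline L$ is a conical symplectic singularity \cite{Ka}.

We write $\cW$ for a formal Weyl algebra over $S$, with $[p_i,q_j]=h\delta_{ij}$. We use the following splitting lemma; see \cite[Proposition 3.3.1]{L1} and \cite[Section 2.5]{L3}.
\begin{itemize}
\item[(S)] The completion of $\cA_t$ at a point of a leaf of dimension $2m$ contains a copy of $\cW$ in $2m$ variables. Any complete bimodule $M$ carrying the operators $h^{-1}\ad a$ splits as $\cW\hot_S\underline M$, where $\underline M$ is the common kernel of the $h^{-1}\ad p_i$ and $h^{-1}\ad q_i$.
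\end{itemize}

For a quantized coherent sheaf $\cM$ on a smooth variety $X$, let $\cM^\infty$ be its jet bundle, the completion of $\cO_X\otimes\cM$ along the diagonal and along $t=0$. Its fibers are the completions of $\cM$, and it has a flat connection. Taking jets and taking horizontal sections are inverse equivalences, by d\'evissage to the case of $\cO_X$-modules. In particular, quantized sheaves pull back along \'etale maps. The proof of (S) is by successive approximation, so it applies to jet bundles locally on $X$, with $\cW_\cO=\cO_X\hot\cW$ in place of $\cW$.

\subsection{Restriction to the leaf}
Let $R,R'$ be the Rees algebras of $\cA/\cJ$ and $\cA/\cJ'$, and let $\cR,\cR'$ be their $t$-adically complete microlocalizations to $L$. Let $\cS$ be the category of coherent graded Poisson $(\cR,\cR')$-bimodules, with $t$ inverted in the morphisms. For such a bimodule $\cM$, let $G(\cM)$ be the span of its homogeneous global sections.

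\begin{lemma}\label{lem:sections}
The bimodule $G(\cM)$ is finitely generated, and $G(\cM)|_L\to\cM$ is injective modulo $t$. Restriction embeds $\HC(\cJ,\cJ')$ fully faithfully into $\cS$, and its image consists of the objects for which this map is bijective. Every graded $t$-saturated sub-bimodule of $M|_L$ is the restriction of a sub-bimodule of $M$.
\end{lemma}

\begin{proof}
The sheaf $\overline\cM$ is filtered by vector bundles on $L$, and the boundary of $L$ has codimension at least two. So $H^0(\overline\cM)$ is finitely generated. It contains $G(\cM)/tG(\cM)$, which gives the first claim. The functor $G$ is right adjoint to restriction and the counit is injective. Hence the unit becomes an isomorphism on $L$, which gives the second claim. For the last one, take the kernel of $M\to G(\mathcal Q)$, where $\mathcal Q$ is the quotient sheaf.
\end{proof}

\subsection{The cover $L_\cJ$}
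An \emph{Azumaya quantization} of a smooth symplectic variety $X$ with a $\C^\times$-action is a graded, $t$-flat, complete sheaf of algebras such that its reduction is Azumaya over $\cO_X$, and its jet algebra is \'etale locally $\Mat_n(\cW_\cO)$, compatibly with the bracket. Its center modulo $h$ is a Poisson deformation of $\cO_X$ over $\C[t]/(h)$.

\begin{proposition}\label{prop:order}
After a refinement, there is a graded algebra $R^+$ with $R\subseteq R^+\subseteq t^{-k}R$, Poisson as a bimodule, whose restriction $\cR^+$ to $L$ is an Azumaya quantization of a finite connected \'etale cover $L_\cJ\to L$.
\end{proposition}

\begin{proof}
A proper quotient of the prime algebra $\cA/\cJ$ has smaller dimension, so it vanishes on $L$. By Lemma \ref{lem:sections}, $\cR$ has no nontrivial graded $t$-saturated ideals.

Locally $\cR^\infty=\cW_\cO\hot Q$ with $Q$ finite over $\cO_L[[t]]$. The nilradical of $\cR^\infty$ is graded and saturated. It is stable under derivations, hence horizontal. So it is zero, and the trace form of $Q$ has nonzero discriminant. For general $y\in L$, the fiber $Q_y$ is therefore an order in a semisimple $\C((t))$-algebra. After a refinement, the latter is a product of matrix algebras.

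Put $\cR_0=\cR$. Let $\cN_i\subset\cR_i$ be the preimage of the nilradical of $\overline{\cR_i}$, and let $\cR_{i+1}=\{a\in\cR[t^{-1}]:a\cN_i\subseteq\cN_i\}$. These are graded coherent algebras and Poisson bimodules. Their formation commutes with completion at $y$, where we obtain $\cW$ tensored with the radical idealizer chain of $Q_y$. That chain stops at a hereditary order \cite[Section 39]{Re}. So $\cR_{i+1}=\cR_i$ at $y$, and hence everywhere, for some $i$.

Each block of the hereditary order is the stabilizer of a periodic chain of lattices. Let $\ell$ be the largest period. If a smaller one occurred, the completion of $\cR_i$ along the ideal $t^{-1}\cN_i^\ell$ would be a proper nonzero $t$-flat graded quotient. So all periods equal $\ell$. Adjoin $t^{1/\ell}$ and put $\cR^+=\sum_{j\geq0}t^{-j/\ell}\cN_i^j$. In a block with lattice chain $(\Lambda_j)$, this is the endomorphism ring of the lattice $\sum t^{-j/\ell}\Lambda_j$. Thus $\overline{\cR^+}$ is a separable $\cO_L$-algebra at $y$, and hence everywhere.

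Let $L_\cJ$ be the spectrum of its center. It is connected, since $\cR$ has no nontrivial ideals. By (S) and the rigidity of matrix algebras, $\cR^+$ is an Azumaya quantization of $L_\cJ$. Take for $R^+$ the preimage of $\cR^+$ in $R[t^{-1}]$.
\end{proof}

\subsection{Twisted local systems}
A \emph{twist} on $X$ is a $\C^\times$-invariant \'etale $2$-cocycle $(g_{abc},\alpha_{ab},\omega_a)$ of the complex $\cO^\times\to\Omega^1\to\Omega^2\to\cdots$. A \emph{twisted local system} is a $g$-twisted vector bundle, with local connections that differ by $\alpha_{ab}$ and have curvature $\omega_a$, which admits an equivariant structure after a refinement. Morphisms are all the horizontal maps.

Let $\cR_1,\cR_2$ be Azumaya quantizations of $X$. Suppose that their centers modulo $h$ are identified by a graded Poisson isomorphism which is the identity modulo $t$. We call a $t$-flat bimodule Poisson if the two actions of this center agree modulo $h$.

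\begin{proposition}\label{prop:twist}
There is a twist $\beta$ on $X$ such that the coherent graded Poisson $(\cR_1,\cR_2)$-bimodules, with $t$ inverted, are equivalent to the $\beta$-twisted local systems.
\end{proposition}

\begin{proof}
Use an equivariant \'etale cover by varieties $T\times\C^\times$, on which all choices can be made homogeneous. Write $\cR_i^\infty=\Mat_{n_i}(\cW_\cO)$, compatibly with the identification of the centers. The connections have the form $\mathrm d+h^{-1}\ad r_i$, where $r_i$ is central modulo $h$, and we may arrange that $r_1\equiv r_2$ modulo $h$. Then the \emph{local model} $\cB=\Mat_{n_1\times n_2}(\cW_\cO)$ has the connection $\mathrm db+h^{-1}(r_1b-br_2)$. Its curvature commutes with both actions, so it is a scalar form. By (S), the jet bundle of any Poisson bimodule is locally $\cB\otimes\cH$, with $\cH$ locally free over $\cO[[t]]$. In particular, any two local models are locally isomorphic.

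Comparing the local models gives a cocycle of degree zero with values in $\cO[[t]]^\times\to\Omega^1[[t]]\to\cdots$. Poisson bimodules are the graded flat connections $\cH$ twisted by this cocycle. After taking the logarithm of its first component, the coefficient of $t^k$ for $k>0$ is a \v Cech--de Rham cocycle of degree $-k$. By Cartan's formula it is a coboundary. So we may assume that the cocycle is independent of $t$, and we call it $\beta$.

Let $\xi$ be the Euler vector field. Let $\vartheta$ be the grading operator of $\cH$ minus $\nabla_\xi$, corrected by a function so that it has trace zero on $\overline\cH$. Then $\vartheta$ is globally defined, $\cO$-linear and horizontal, and $\vartheta t=t(\vartheta+1)$. So $\cH$ is the product of its generalized eigenbundles $\cH^\mu$, and $t:\cH^\mu\to\cH^{\mu+1}$ is bijective when the real part of $\mu$ is large. Thus $\cH[t^{-1}]\cong\cH_0((t))$ for a twisted local system $\cH_0$. Finally, the horizontal maps $\cH_0((t))\to\cH_0'((t))$ of degree zero are exactly the horizontal maps $\cH_0\to\cH'_0$.
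\end{proof}

We apply this on $L_\cJ\times_LL_{\cJ'}$. The jet algebra of $\cA_t$ surjects onto the centers modulo $h$ of both $(\cR^+)^\infty$ and $(\cR'^+)^\infty$. Let $Z$ be the locus where the two kernels agree. They are horizontal, so $Z$ is a union of components, and over $Z$ the two centers are identified. Any object $\cM$ of $\cS$ may be replaced by $\cR^+\cM\cR'^+$, which is a sheaf on the fiber product. By (S) it is supported on $Z$. We conclude the following.

\begin{corollary}\label{cor:S}
The category $\cS$ is equivalent to the category of $\beta$-twisted local systems on $Z$.
\end{corollary}

An untwisted equivariant connection on $Z$ is regular: the boundary has codimension at least two, and equivariance gives logarithmic poles at infinity. Its monodromy factors through the algebraic fundamental group, which is finite \cite{Na}. Suppose that a component carries a twisted local system $\cH_0\neq0$. Then $\sHom(\cH_0,-)$ identifies twisted local systems on it with equivariant modules over the fiber of $\sEnd(\cH_0)$, that is, with projective representations with a fixed cocycle.

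\section{Quantized bundles on the punctured plane}\label{sec:plane}

\subsection{The defect}
In this section $\cO=\C[[x,y]]$, $U$ is the punctured spectrum of $\cO$, and $\cW$ is the sheaf $\cO_U[[t]]$ with the Moyal product, $[x,y]=h$. Fix a finite group $\Gamma\subset\mathrm{SL}_2(\C)$. An \emph{object} is a nonzero $\Gamma$-equivariant locally free right $\cW$-module $E$ of finite rank. Vector bundles on $U$ extend to the disc, so $\overline E\cong\cO\otimes W_E$ for a representation $W_E$.

We write $H^i(E,F)=H^i(U,\sHom(E,F))^\Gamma$, and similarly for the reductions. Let $\Sigma(E,F)$ be the image of $H^0(E,F)$ in $H^0(\overline E,\overline F)$, and let $T(E,F)$ be the $t$-torsion of $H^1(E,F)$. The \emph{defect} is
\[
\delta(E,F)=\operatorname{codim}\Sigma(E,F)=\dim\ker\big(t:T(E,F)\to T(E,F)\big).
\]
It is unchanged by refinement. The residue pairing identifies $H^1(\overline F,\overline E)$ with the continuous dual of $H^0(\overline E,\overline F)$.

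\begin{lemma}\label{lem:duality}
Suppose that $\delta(E,F)<\infty$. Then $T(F,E)$ has finite length, its image in $H^1(\overline F,\overline E)$ is $\Sigma(E,F)^\perp$, and $\delta(F,E)=\delta(E,F)$. A class $\xi\in H^1(F,E)$ with $\xi a=0$ for all $a\in H^0(E,F)$ is torsion.
\end{lemma}

\begin{proof}
We use the cover of $U$ by the charts $x\neq0$ and $y\neq0$, on which all objects are free. On the overlap, the coefficient of $x^{-1}y^{-1}$ is a trace on $\cW$, because the higher terms of the Moyal product are total derivatives. It vanishes on sections that extend to either chart. So it defines an $S$-linear map $\Tr:H^1(E,E)\to S$ which lifts the residue.

Note also that $H^1(F,E)$ has no nonzero submodule $D$ with $tD=D$. Indeed, if cochains satisfy $c_n-tc_{n+1}=\partial b_n$ for all $n$, then $c_0=\partial\sum t^nb_n$.

Let $T=T(F,E)$, and let $K\supseteq T$ be the set of $\xi$ with $\Tr(\xi a)=0$ for all $a$. Both are saturated submodules, so
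\[
T/tT\subseteq K/tK\subseteq\Sigma(E,F)^\perp .
\]
Thus $T/tT$ is finite-dimensional. Then $t^kT=t^{k+1}T$ for some $k$, so $t^kT=0$ and $T$ has finite length. We get $\delta(F,E)=\dim T/tT\leq\dim\Sigma(E,F)^\perp\leq\delta(E,F)$. By symmetry all these are equalities. Hence $K=T+tK$, so $t^kK=t^{k+1}K=0$ and $K=T$.
\end{proof}

We say that $E$ and $F$ are \emph{linked}, and write $E\sim F$, if $\delta(E,F)<\infty$. By the lemma this relation is symmetric, and it implies that $\Sigma(E,F)$ contains all sections vanishing to a high enough order. Since $\Gamma$ acts freely on $U$, it follows that the relation is transitive. We call $E$ \emph{algebraic} if $E\sim E$.

\begin{lemma}\label{lem:ext}
Let $0\to E\to G\to F\to0$ be an extension with class $\xi$, and let $K$ be linked to $E$ and $F$. Put $\rho=\dim\big(\overline\xi\circ H^0(\overline K,\overline F)\big)$. Then
\[
\delta(K,G)\geq\delta(K,E)+\delta(K,F)-\rho,
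\]
with equality if $\xi$ is torsion.
\end{lemma}

\begin{proof}
Let $P$ and $Q$ be the kernel and image of $\xi:H^0(K,F)\to H^1(K,E)$. Let $P_0$ be the kernel of $\overline\xi$ on $H^0(\overline K,\overline F)$; it has codimension $\rho$. The map $P/tP\to P_0$ has kernel $Q[t]=\ker(t|_Q)$, and its cokernel has dimension $\delta(K,F)+\dim Q/tQ-\rho$. Reduce the sequence $0\to H^0(K,E)\to H^0(K,G)\to P\to0$ modulo $t$, and compare it with $0\to H^0(\overline K,\overline E)\to H^0(\overline K,\overline G)\to P_0\to0$. The snake lemma gives
\[
\delta(K,G)=\delta(K,E)+\delta(K,F)-\rho+\dim Q/tQ-\dim Q[t].
\]
The torsion of $Q$ has finite length. So the last difference is nonnegative, and it is zero when $Q$ is torsion.
\end{proof}

\subsection{Standard objects}
Let $\eu$ be the derivation of $\cW$ giving weight $d/2$ to $x,y$ and weight $1$ to $t$. We call $E$ \emph{homogeneous} if $\eu$ lifts to an equivariant operator on $E[t^{-1}]$. Equivalently, the obstruction to lifting $\eu$ to $E$, which lies in $H^1(E,E)$, is torsion. An object graded for other weights of $x,y$ is also homogeneous, since the two derivations differ by a multiple of $h^{-1}\ad(xy)$.

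\begin{lemma}\label{lem:bimod}
An equivariant coherent $t$-flat $\cW$-bimodule $\mathcal K$ on $U$ with $[\cW,\mathcal K]\subseteq h\mathcal K$ is isomorphic to $\cW\otimes V$ for a representation $V$ of $\Gamma$.
\end{lemma}

\begin{proof}
The commuting operators $h^{-1}\ad x$ and $h^{-1}\ad y$ make $\overline{\mathcal K}$ a flat connection. It extends to the disc, so it is trivial. Since $H^1_{\rm dR}(U)=0$, its horizontal sections lift to all orders. They give a basis of $\mathcal K$ commuting with $\cW$.
\end{proof}

\begin{lemma}\label{lem:normal}
Give $x,y$ positive weights with sum $d$, compatibly with $\Gamma$. The pullback to $U$ of any Azumaya quantization $\cR_1$ of $(\C^2\setminus0)/\Gamma$ has the form $\sEnd(E)$ for a graded object $E$.
\end{lemma}

\begin{proof}
Put $U_0=\C^2\setminus0$. The space $H^1(U_0,T_{U_0})$ lives in degrees less than $-d$, and $H^0(U_0,\wedge^2T_{U_0})$ lives in degrees at least $-d$. So the center of $\cR_1/h$ is the trivial Poisson deformation, and we may apply Proposition \ref{prop:twist} to $\cR_1$ and the Weyl algebra. It suffices to find a twisted local system of rank one.

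The gerbe underlying $\beta$ is that of $\overline{\cR_1}$. By purity, the pullback of this algebra to $U_0$ extends to an Azumaya algebra on $\C^2$. Being graded, it is equivariantly isomorphic to $\C[x,y]\otimes\Mat_n$. As $H^2(\Gamma,\C^\times)=0$, the action of $\Gamma\times\C^\times$ lifts to $\C^n$, so the gerbe is trivial. The remaining obstructions lie in the degree zero parts of $H^1(U_0,\Omega^1)$ and $H^0(U_0,\Omega^2)$, which vanish.
\end{proof}

Let $\widehat A_c$ be the completed Rees algebra of $A_c$. An object $E$ is \emph{standard with parameter $c$} if $\overline E=\cO$ and there is an isomorphism $\widehat A_c\cong\End(E)$ which is the identity modulo $t$.

\begin{lemma}\label{lem:standard}
For every $c$ there is a standard object $E_c$, unique up to isomorphism. In particular, $E_c$ is isomorphic to its twist by any equivariant automorphism of $\cW$ which is the identity modulo $t$.
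\end{lemma}

\begin{proof}
For existence, apply Lemma \ref{lem:normal} to $A_c$ and tensor with a character of $\Gamma$. Two standard objects $E,E'$ give two identifications of $\widehat A_c/h$ with $(\cW/h)^\Gamma$. These differ by a Poisson automorphism which is the identity modulo $t$. Its logarithm is Hamiltonian, so it lifts to an automorphism $\exp(h^{-1}\ad f)$ of $\widehat A_c$, with $f\in t\widehat A_c$. Hence we may assume that the identifications agree. The resulting isomorphism $\sEnd(E)\cong\sEnd(E')$ is then given by a bimodule as in Lemma \ref{lem:bimod}, with reduction $\cO$. This bimodule is trivial, so $E\cong E'$.
\end{proof}

\subsection{Minimizing the defect}
We need the following fact on noncommutative rank \cite{IQS}. Let $\mathfrak b\subseteq\Mat_w(\C)$ be a subspace such that no $\Mat_n(\mathfrak b)$ contains an invertible matrix. Then there are subspaces $P,Q\subseteq\C^w$ with $\mathfrak bP\subseteq Q$ and $\dim Q<\dim P$.

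\begin{proposition}\label{prop:min}
Every homogeneous algebraic object $E$ is linked to a homogeneous object $F$ such that $W_F$ is irreducible and $\delta(F,F)=0$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the smallest class of objects which contains $E$ and is closed under summands and under extensions with torsion class. Its objects are homogeneous, since such extensions split after inverting $t$. They are linked to $E$ by Lemma \ref{lem:ext}. Choose $K\in\mathcal C$ such that $W_K$ contains every irreducible representation occurring in $\mathcal C$. Put
\[
\varphi(F)=\delta(K,F)/\rk F,\qquad\varphi_0=\inf_{F\in\mathcal C}\varphi(F)\geq0 .
\]
The value of $\varphi$ on a direct sum is an average, so the infimum may be taken over indecomposable objects. We claim that if $F\in\mathcal C$ is indecomposable and $\varphi(F)<\varphi_0+1/(2|\Gamma|)$, then $W_F$ is irreducible.

Let $\mathfrak a$ be the image of $\End(F)$ in $\End_\Gamma(W_F)=\prod_i\Mat_{w_i}$, and let $\mathfrak a^\perp$ be its orthogonal for the trace form. Suppose that some $u\in\Mat_n(\mathfrak a^\perp)$ is invertible. By Lemma \ref{lem:duality}, the class $u\otimes x^{-1}y^{-1}$ lifts to $T(F^n,F^n)$. For the corresponding extension $G$ we have
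\[
\rho=n\dim\Hom_\Gamma(W_K,W_F)\geq n\rk F/|\Gamma|.
\]
Lemma \ref{lem:ext} gives $\varphi(G)\leq\varphi(F)-1/(2|\Gamma|)<\varphi_0$, which is impossible.

So for some $i$, the projection $\mathfrak b$ of $\mathfrak a^\perp$ to $\Mat_{w_i}$ has no invertible matrix in any $\Mat_n(\mathfrak b)$. Otherwise a general element of $\Mat_n(\mathfrak a^\perp)$ would be invertible for sufficiently divisible $n$. Take $P,Q$ as above, a vector $p\in P\setminus Q$, and a functional $f$ with $f(Q)=0$ and $f(p)=1$. The rank one idempotent $p\otimes f$ is orthogonal to $\mathfrak b$, so it lies in $\mathfrak a$. By completeness it lifts to an idempotent of $\End(F)$. As $F$ is indecomposable, the claim follows.

The objects in the claim have rank dividing $|\Gamma|$. So $\varphi_0$ is attained at one of them, say $F$. If $\delta(F,F)>0$, choose $\xi\in T(F,F)$ with $\overline\xi\neq0$. Then $\rho>0$, because $\overline F$ is a summand of $\overline K$. The extension $G$ defined by $\xi$ has $\varphi(G)<\varphi_0$, a contradiction.
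\end{proof}

\subsection{Passing to rank one}
We will use Losev's classification \cite[Theorem 3.4]{L5}, in the form given in \cite[Section 2.3]{L4}. Every filtered quantization of $\C^2/\Gamma$ is some $A_c$, and it determines $c$ up to the finite Weyl group.

\begin{theorem}\label{thm:link}
After a refinement, every homogeneous algebraic object is linked to some $E_c$.
\end{theorem}

\begin{proof}
Take $F$ as in Proposition \ref{prop:min}. Since $T(F,F)=0$, the derivation $\eu$ lifts to $F$. The algebra $\Lambda_t=\End(F)$ is a flat deformation of $\Lambda=\End(\overline F)$. We will lift the right $\Lambda$-module $M=H^0(\overline F,\cO)$ to $\Lambda_t$.

\emph{Step 1. We have $\dim\Ext^2_\Lambda(M,M)=\dim\Ext^1_\Lambda(M,M)<\infty$.} Let $\Pi=\End(\bigoplus_j\cO\otimes V_j)$, the sum being over the irreducible representations. This is the completed preprojective algebra of the McKay graph, and $\Lambda=e_i\Pi e_i$ for some $i$. It is a symmetric order with an isolated singularity. Its indecomposable Cohen--Macaulay modules are the $H^0(\overline F,\cO\otimes V_j)$, and the stable Hom spaces between them are the spaces $e_k(\Pi/\Pi e_i\Pi)e_j$. Reversing arrows shows that $\dim\underline{\Hom}$ is symmetric in its two arguments. By Auslander--Reiten duality \cite{Au},
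\[
\Ext^2(M,M)=\Ext^1(\Omega M,M)\cong\underline{\Hom}(M,\Omega M)^* .
\]
This has the same dimension as $\underline{\Hom}(\Omega M,M)=\Ext^1(M,M)$.

\emph{Step 2. Lifting $M$.} The functor of lifts of $M$ to $\Lambda_t\otimes_SS'$, for Artin local $S$-algebras $S'$, has a hull $\mathfrak D$. By obstruction theory and Step 1, $\mathfrak D=S[[s_1,\dots,s_a]]/(f_1,\dots,f_a)$. So $\dim\mathfrak D\geq1$. We claim that $\mathfrak D/t$ is Artinian.

If not, there is a nonconstant map $\mathfrak D/t\to\C[[s]]$, of order $n$ say. It gives a deformation $M_s$ of the $\Lambda$-module $M$. Modulo $s^{n+1}$ this is the base change of a nontrivial first order deformation, so it is nontrivial. On the other hand, over $U\times\operatorname{Spf}\C[[s]]$ we have $M_s=\sHom(\overline F,\mathcal L)^\Gamma$ for an equivariant line bundle $\mathcal L$ deforming $\cO$. The pullback of $M_s$ to the factorial ring $\C[[x,y,s]]$ has free determinant, so a positive power of $\mathcal L$ is trivial. Taking the logarithm of a transition function shows that $\mathcal L$ is equivariantly trivial. As $M$ has depth two, $M_s/s^{n+1}$ is determined by its restriction to $U$, so it is trivial. This proves the claim.

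Thus $\mathfrak D$ is finite over $S$ and has dimension one. After a refinement it has an $S$-point. We obtain a $t$-flat $\Lambda_t$-module $P$ with $\overline P=M$.

\emph{Step 3. Every continuous derivation $D$ of $\Lambda_t$ with $Dt\in\C t$ lifts to $P$.} Twist $P[[s]]$ by the automorphism $\exp(sD)$ of $\Lambda_t[[s]]$. The result is a lift of $M$ over $S[[s]]$. It is induced by a map $\mathfrak D\to S[[s]]$ extending the chosen point. The image of this map is integral over $S$, hence contained in $S$. So the twisted module is isomorphic to $P[[s]]$, by an isomorphism which we may take to be the identity modulo $s$. Its linear term is an operator $\nabla$ with $\nabla(pr)=\nabla(p)r+pD(r)$.

\emph{Step 4.} The object $E=P\otimes_{\Lambda_t}F$ has reduction $\cO$ and is linked to $F$. Let $a\in\cO^\Gamma$. Since $H^1(F,F)$ is torsion-free, the scalar endomorphism $a$ of $F/hF$ lifts to some $\tilde a\in\Lambda_t$. Then $D=h^{-1}\ad\tilde a$ is a derivation of $\Lambda_t$. If $\nabla$ is its lift, the map $p\mapsto p\tilde a+h\nabla(p)$ is $\Lambda_t$-linear and reduces to $a$. Therefore $\End(E)$ is a flat deformation of $\cO^\Gamma$, commutative modulo $h$ and inducing the standard bracket.

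By Step 3, $\eu$ lifts to $P$, and hence to $\End(E)$. The semisimple part of this derivation is a grading, which makes $\End(E)$ the completed Rees algebra of a filtered quantization of $\C^2/\Gamma$. By Losev's classification, $E$ is standard.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Proposition \ref{prop:order} applies to the ideal $0$, with $L$ the punctured surface. The normalized cone over $L_0$ has a nowhere vanishing $2$-form of positive degree away from the vertex. So it is a rational Gorenstein singularity, that is, a quotient $\C^2/\Gamma$ with a linear grading. Lemma \ref{lem:normal} gives a graded object $E$, which is algebraic because of the sections coming from $R^+$. By Theorem \ref{thm:link}, $E\sim E_c$ for some $c$, and by Lemma \ref{lem:normal} we may grade $E_c$ with the same weights.

Take the homogeneous parts of $H^0(E_c,E)$ and $H^0(E,E_c)$, and set $t=1$. We get a Morita context, with trace ideals of finite codimension, between $A_c$ and an algebra $\cA^+$ containing $\cA$ with finite codimension. Multiplying both bimodules by the largest ideal of $\cA^+$ contained in $\cA$ gives the required context.
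\end{proof}

\section{Kleinian types}\label{sec:types}

\subsection{Reflections}
\begin{proposition}\label{prop:weyl}
We have $E_c\sim E_{c'}$ if and only if $c'\in W^a_\Gamma c$. Moreover, $E_c\otimes\chi\sim E_{\chi c}$ for every character $\chi$.
\end{proposition}

\begin{proof}
We may assume $\Gamma\neq1$. The object $\widehat H_ce\otimes_{\widehat A_c}E_c$ has endomorphism algebra $\widehat H_c$, the completed Rees algebra of $H_c$. Its summand cut out by the idempotent $e_\chi$ of $\chi$ has reduction $\cO\otimes\chi^{-1}$, and $e_\chi H_ce_\chi\cong A_{\chi c}$. This gives the last claim.

By \cite[Theorem 3.4]{CBH}, $H_c$ is Morita equivalent to the deformed preprojective algebra $\Pi^\lambda$, and $A_c=e_0\Pi^\lambda e_0$. A \emph{frame of weight $\lambda$} is a family of objects $E_i$ with $\overline{E_i}=\cO\otimes V_i$, together with morphisms that lift the arrows of $\Pi$ and satisfy the relations of $\Pi^{h\lambda}$. The defects between members of a frame vanish, and its member $E_0$ is standard. Conversely, the summands of the object above form a frame with $E_0=E_c$.

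Frames can be reflected as in \cite[Section 5]{CBH}. Let $E_\oplus$ be the sum of the $E_j$ over the edges $j$ adjacent to $i$. The arrows give maps $\mu:E_i\to E_\oplus$ and $\pi:E_\oplus\to E_i$ with $\pi\mu=h\lambda_i$. Modulo $t$ they form the Koszul sequence, which is exact on $U$. Put $E_i'=\operatorname{coker}\mu$, with projection $\pi'$. Then $\mu\pi-h\lambda_i=\mu'\pi'$ for a unique $\mu'$. Replacing $(E_i,\mu,\pi)$ by $(E_i',\mu',\pi')$ gives a frame of weight $s_i\lambda$, linked to the old one. This proves the ``if'' part.

Now let $F=E_{c'}$ be linked to a frame $(E_i)$ for $c$. Put $v_i=\delta(E_i,F)$, and let $w$ be the coordinate vector of the vertex $0$. Lemma \ref{lem:ext}, applied to $0\to E_i\to E_\oplus\to E_i'\to0$, gives $\delta(F,E_i')\leq v_i+(w-Cv)_i$. So, after finitely many reflections, we may assume that $w-Cv\geq0$.

The module $H^0(\bigoplus E_i,F)$ reduces to a submodule of the projective $\Pi$-module at the vertex $0$, with quotient of dimension vector $v$. As $\Pi$ has global dimension two, this module has a projective resolution of length one. We obtain a sequence $0\to G_1\to G_0\to F\to0$, where $G_0,G_1$ are sums of the $E_i$ with multiplicities differing by $w-Cv$. Every map $G_1\to F$ lifts to $G_0$, so the class of the sequence is torsion by Lemma \ref{lem:duality}. Lemma \ref{lem:ext} with $K=E_0$ gives $\rho=v_0$. The value of $\rho$ is the same for $K=F$, because $\overline F=\overline{E_0}$. Hence
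\[
0=\delta(F,F)=v_0+v\cdot(w-Cv).
\]
So $v_0=0$, the identity of $\cO$ lifts, and $F\cong E_0$.

We thus have an isomorphism $\widehat A_{c'}\cong\widehat A_{c''}$, equal to the identity modulo $t$, for some $c''\in W^a_\Gamma c$. The automorphisms which are the identity modulo $t$ form a pro-unipotent group, so the two gradings are conjugate under it. Hence the isomorphism can be chosen graded. By Losev's classification, $c'$ and $c''$ are conjugate.
\end{proof}

\subsection{The type of an object}
Let $E$ be a homogeneous algebraic object. Consider the representations $V$ with $\delta(E,E\otimes V)<\infty$. We have $\delta(E\otimes V'^*,E\otimes V)=\delta(E,E\otimes V\otimes V')$. Since linking is symmetric and transitive, this class is closed under duals and tensor products, and it depends only on the linking class of $E$. It is also closed under sums and summands. So it consists of the representations of $\Gamma/N$ for a normal subgroup $N=N(E)$.

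For a subgroup $\Delta\subseteq\Gamma$, Frobenius reciprocity gives
\begin{equation}\label{eq:frob}
\delta_\Delta(E,F)=\delta_\Gamma(E,F\otimes\C[\Gamma/\Delta]).
\end{equation}
Thus $E$ is algebraic over $\Delta$ if and only if $N\subseteq\Delta$. By Theorem \ref{thm:link}, the restriction of $E$ to $N$ is linked to a standard object $E_c$ for $N$. We call $(N,c)$ the \emph{Kleinian type} of $E$. By Proposition \ref{prop:weyl}, $c$ is well defined up to $W^a_N$. The type is unchanged by linking and by restriction to a subgroup containing $N$. By Lemma \ref{lem:standard}, it is also unchanged by twisting with an equivariant automorphism of $\cW$ which is the identity modulo $t$.

The type is computed from the parameter of Theorem \ref{thm:link} as follows.

\begin{proposition}\label{prop:N}
The group $N(E_c)$ is the smallest normal subgroup $N$ such that $W^a_\Gamma c$ contains an element $c^0$ of $\C N$. The type of $E_c$ is $(N,c^0)$.
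\end{proposition}

\begin{proof}
If $c^0\in\C N$, then the algebra $A_{c^0}$ for $\Gamma$ is the algebra of $\Gamma/N$-invariants in the one for $N$. So the latter is the \'etale pullback of the former over $U$, and $E_{c^0}$ restricts to the standard object for $N$. Hence $N(E_c)\subseteq N$.

Conversely, let $(N,c^0)$ be the type of $E_c$. By Proposition \ref{prop:weyl}, the orbit $W^a_Nc^0$ is stable under conjugation by $\Gamma$, which acts by diagram automorphisms. The orbit has positive level, so it has a unique element which is dominant for the lexicographic order on $\C$. We may therefore take $c^0$ to be $\Gamma$-invariant. Then $E_{c^0}$ and $E_c$ are linked over $N$, hence over $\Gamma$, and $c^0\in W^a_\Gamma c$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $E,E'$ be homogeneous algebraic objects for groups $\Gamma_1,\Gamma_2$, of types $(N,c)$ and $(N',c')$. Let $V\neq0$ be a representation of $\Delta=\Gamma_1\cap\Gamma_2$. Then $E'\sim E\otimes V$ over $\Delta$ if and only if $N=N'$, this group acts on $V$ through a character $\chi$, and $c'\in W^a_N(\chi c)$.
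\end{proposition}

\begin{proof}
The conditions imply linking over $N$ by Proposition \ref{prop:weyl}, and hence linking over $\Delta$.

Conversely, suppose that $E'\sim E\otimes V$. Then $E\otimes V$ is algebraic over $\Delta$, that is, $\delta_\Delta(E,E\otimes\End V)<\infty$. So $N\subseteq\Delta$ and $N$ acts trivially on $\End V$, which gives $\chi$. It follows that $E\otimes V\sim E\otimes V\otimes\C[\Delta/N]$. By \eqref{eq:frob}, $E'\sim E\otimes\chi$ over $N$. In particular, $N'\subseteq N$. The relation $E\sim E'\otimes V^*$ gives the opposite inclusion. Now apply Proposition \ref{prop:weyl} to $N$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Slices}\label{sec:slices}
Fix a point $z$ on each codimension two leaf of $\overline L$, and split the completions at $z$ by (S). Let $B$ be the centralizer of the Weyl factor in the completion of $R^+$. We first grade $B$.

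The Euler derivation of the Rees algebra of $\cA/\mathcal I$ extends to the completion. Subtracting a derivation $h^{-1}\ad a$, we may assume that it multiplies the $p_i,q_i$ by $d/2$, so that it preserves their centralizer. The centralizer reduces modulo $t$ to the formal slice of $Y$. This slice is conical, and we scale its weights so that the bracket has degree $-d$. Our derivation differs from the Euler field of the slice by a Poisson derivation, and these are Hamiltonian \cite[Section 2.5]{L5}. After one more subtraction, the two agree modulo $t$. The resulting derivation preserves $B$, and its semisimple part makes $B$ the completion of a graded algebra.

As in the proof of Theorem \ref{thm:surface}, each branch $b$ is normalized by a linearly graded quotient $\C^2/\Gamma_b$. The cover $L_\cJ$ splits over $U$. On the component containing the sheet $v$, the algebra $B$ gives an Azumaya quantization of $(\C^2\setminus0)/\Gamma_v$. By Lemma \ref{lem:normal}, its pullback is $\sEnd(E_v)$ for a graded $\Gamma_v$-equivariant object $E_v$. This object is algebraic, because $\overline B$ maps onto a subalgebra of finite codimension in $\End(\overline{E_v})$. We fix such an $E_v$, and define $(N_{b,v},c_{b,v})$ to be its Kleinian type. We do the same for $\cJ'$.

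\subsection{Extension across the boundary}
Let $\cM\in\cS$ be an $(\cR^+,\cR'^+)$-bimodule, so that $\overline\cM$ is a vector bundle on $L$. Let $F_n$ be the image of $H^0(\cM/t^{n+1})$ in $F_0=H^0(\overline\cM)$. Let $D_n\subseteq H^1(\overline\cM)$ be the image of $H^0(\cM/t^n)$ under the connecting map. These are finitely generated $\C[\overline L]$-modules carrying the operators $h^{-1}\ad a$. The $F_n$ decrease, the $D_n$ increase, and
\[
F_n/F_{n+1}\cong D_{n+1}/D_n .
\]
Suppose that the chains are constant from $n_0$ on. Then any section modulo $t^n$, for $n>n_0$, lifts one step further after adding a multiple of $t^{n-n_0}$. So $F_{n_0}$ is the image of the global sections. Moreover, $F_0/F_{n_0}$ vanishes on $L$, since $H^1(\overline\cM)$ does.

Completion at $z$ is flat, so it commutes with the \v Cech cohomology of the sheaves $\cM/t^n$. On the charts defined by elements of the slice, the completed sections are unions of finitely generated modules to which (S) applies. The centralizers therefore form a bimodule $\underline\cM$ on the punctured slice, and the completion of $F_n(\cM)$ at $z$ is $F_n(\underline\cM)[[p,q]]$. The quotients $F_n(\underline\cM)/F_{n+1}(\underline\cM)$ have finite length. So the chain $F_n(\underline\cM)$ stabilizes if and only if $\underline\cM$ has \emph{finite defect}, meaning that its global sections have an image of finite codimension in $F_0(\underline\cM)$.

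\begin{proposition}\label{prop:extend}
The object $\cM$ is the restriction of a HC bimodule if and only if $\underline\cM$ has finite defect for every $z$.
\end{proposition}

\begin{proof}
If $\cM$ is such a restriction, then by Lemma \ref{lem:sections} the cokernel of $G(\cM)\to F_0$ vanishes on $L$. It surjects onto every $F_0/F_n$. So the lengths of the $F_0(\underline\cM)/F_n(\underline\cM)$ are bounded, and the defect is finite.

Conversely, assume that the defects are finite. By Lemma \ref{lem:sections} and the discussion above, it suffices to show that the chain $D_n$ stabilizes. Let $\Xi$ be the union of the leaves of codimension at least four in $\overline L$. There is an $n_0$ such that, for $n\geq n_0$, the support of $D_{n+1}/D_n$ misses all the points $z$. Being a union of leaves, it lies in $\Xi$. So all $D_n/D_{n_0}$ lie in the middle term of the exact sequence of local cohomology
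\[
H^0_\Xi\big(H^1(\overline\cM)\big)\to H^0_\Xi\big(H^1(\overline\cM)/D_{n_0}\big)\to H^1_\Xi(D_{n_0}).
\]
We show that the outer terms are finitely generated, using Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA}.

The associated subvarieties of $D_{n_0}$ are closures of leaves. Each of them either lies in $\Xi$ or meets it in codimension at least two. This settles the term on the right. For the term on the left, let $j$ be the inclusion of $L$ into $\overline L\setminus\Xi$. By the Leray sequence, that term is $H^1(\overline L\setminus\Xi,j_*\overline\cM)$. The sheaf $j_*\overline\cM$ is $S_2$, and its non-Cohen--Macaulay locus is a union of leaves, hence empty. Since $\Xi$ has codimension at least four, the finiteness theorem applies again.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:sections} and Corollary \ref{cor:S}, $\HC(\cJ,\cJ')$ is a full subcategory of the $\beta$-twisted local systems on $Z$. It remains to translate the condition of Proposition \ref{prop:extend}.

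The bimodule $\underline\cM$ is a direct sum over the branches $b$ and the $\Gamma_b$-orbits of sheets $(v,v')$ of $Z$. The pullback of a summand to $U$ is an $(\sEnd(E_v),\sEnd(E_{v'}))$-bimodule, equivariant for $\Delta=\Gamma_v\cap\Gamma_{v'}$. The identification of the two centers modulo $h$ is a Poisson automorphism of $\cW/h$ which is the identity modulo $t$. It is the exponential of a Hamiltonian derivation, so it lifts to a $\Delta$-equivariant automorphism $\sigma$ of $\cW$. By Morita equivalence and Lemma \ref{lem:bimod}, our bimodule is
\[
\sHom(E_{v'}^\sigma,E_v\otimes V)
\]
for a representation $V$ of $\Delta$.

Let us identify $V$. Tensor the jet bundle of $\sHom(E^\sigma_{v'},E_v)$ with the Weyl factor at $z$. We obtain a flat equivariant local model, in the sense of Proposition \ref{prop:twist}, over all of $U$. It trivializes the pullback of $\beta$. In this trivialization, the twisted local system of $\cM$ pulls back to $\cO\otimes V$. Thus $V$ is the local monodromy at $(b,v,v')$.

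The summand has finite defect if and only if $V=0$ or $E^\sigma_{v'}\sim E_v\otimes V$ over $\Delta$. If $V\neq0$, both this relation and conditions (1)--(3) force $E_{v'}$ to be algebraic over $\Delta$. In that case twisting by $\sigma$ preserves its type. So Proposition \ref{prop:local} shows that the relation is equivalent to (1)--(3). \qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
Here $Z=L$, and the bimodule $\cR^+$ trivializes $\beta$. Taking $E_{v'}=E_v$, we obtain the same trivialization along the branches. The local condition is then $E_v\otimes V\sim E_v$. By the definition of $N_{b,v}$, it says that this group acts trivially on $V$.
\end{proof}

\end{document}
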